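\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\title{\textbf{On non-central limit theorems and rates of convergence for log-concave random fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dobrushin--Major--Taqqu theorem is extended to all homogeneous log-concave random fields with regularly varying covariance. No Gaussian, linear or other representation of the field is assumed. Integrals of a smooth function of Appell rank $\kappa$ have variance of the same order as in the Gaussian case, and their limits are the $\kappa$-th Wick powers of the scaling limits of the field. These are Hermite-type distributions whenever linear functionals are asymptotically normal. For long-range Gibbs fields with convex interaction we treat all square-integrable functions and prove convergence to Hermite-type distributions of every order, with a power rate in the uniform metric.
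\end{abstract}

\section{Introduction}

This paper is concerned with integrals $K_r=\int_{r\Delta}G(\eta(x))\dd x$ of a long-range dependent random field $\eta$ over a growing window. Empirical moments and volumes of excursion sets are statistics of this kind. For Gaussian $\eta$ their behaviour is well understood. Following an example of Rosenblatt \cite{ros}, Taqqu \cite{ta0,ta2} and Dobrushin and Major \cite{dob} showed that one integer, the Hermite rank of $G$, determines both the normalization and the limit law, and that the limit is not normal if the rank exceeds one. Rates of convergence were found by Breton and Nourdin \cite{bre} for Hermite variations, by Anh, Leonenko and Olenko \cite{alo} for general functionals with Rosenblatt-type limits, and in \cite{alov} for higher ranks.

These results rest on the Wiener chaos expansion, and their known extensions use a substitute for it. For moving averages of independent variables, Appell polynomials take the place of Hermite polynomials, see Surgailis \cite{sur}, Avram and Taqqu \cite{avr}, Ho and Hsing \cite{ho} and, for fields, \cite{pil}. Fields built from sums of squares of Gaussian fields admit Laguerre expansions \cite{lrt}. A field that is specified by its densities, or by an interaction between its values, comes with no such expansion. For these fields the closest result we know is due to Deuschel and Rodriguez \cite{deu}. They treat $G(u)=u^2$ for the nearest-neighbour gradient model on $\Z^3$ and obtain the Wick square of the free field.

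We show that the non-central limit theorem needs no representation of the field. It is enough that the finite-dimensional distributions are log-concave and that the covariance is regularly varying with index $-\alpha$. For a smooth $G$ of Appell rank $\kappa<d/\alpha$, Theorem~\ref{main} gives the exact order of $\Var K_r$, a reduction principle with a power rate in the uniform metric, and all limit distributions. The nonlinear problem is thereby reduced to the linear one: a central limit theorem for $G(u)=u$ implies the Hermite-type limit theorems of all ranks. Example~\ref{ex1} shows that the linear functionals need not be asymptotically normal.

Theorem~\ref{gibbs} deals with Gibbs fields whose formal Hamiltonian is
\[
\frac12\sum_{x\ne y}\|x-y\|^{-d-s}\,V(\eta(x)-\eta(y)),
\]
where $V$ is uniformly convex and need not be close to a quadratic function. Here we prove the central limit theorem for linear functionals, remove all smoothness conditions on $G$, and obtain an explicit rate of convergence to the Hermite-type distribution. As far as we know, limits of order three or more, and rates in non-central limit theorems, were not available for non-Gaussian Gibbs fields.

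In place of the chaos expansion we iterate a Poincar\'e inequality. For log-concave fields this inequality is the Kannan--Lov\'asz--Simonovits (KLS) conjecture, recently proved by Bizeul, Klartag and Lehec \cite{bkl} using a criterion of Song and Zhang. For Gibbs fields it is the Brascamp--Lieb inequality \cite{bl}. The iteration is a known device in concentration of measure \cite{ada,got}. Its second-order case, together with a comparison of the field with its local averages, was used in \cite{deu}, and Lemma~\ref{coarse} below extends that comparison to all orders. We pass from mean-square bounds to the uniform metric as in \cite{alo}.

Section~\ref{s2} fixes the notation. Section~\ref{s3} contains the assumptions and the auxiliary results. The two main theorems are stated and proved in Section~\ref{s4} and illustrated in Section~\ref{s5}. Section~\ref{s6} lists what remains open.

\section{Notations}\label{s2}

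We write $|\cdot|$ for the Lebesgue measure, $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_q$ for the norm of $L_q(\Omega)$, and $\chi_A$ for the indicator of $A$. Positive constants $C$ and $c$ may change from line to line. A \emph{test function} is a bounded measurable function on $\R^d$ with bounded support. The class $\mathcal S_m$ consists of the $C^m$ functions whose derivatives of orders $0,\dots,m$ grow at most polynomially. For a sequence $a$ on $\Z^d$ we put $|a|_2^2=\sum a(x)^2$ and $\hat a(\lambda)=\sum a(x)e^{i(\lambda,x)}$, where $\lambda\in\Pi:=[-\pi,\pi]^d$.

The field $\eta$ is real-valued, has zero mean and is strictly homogeneous. It is either a measurable mean-square continuous field on $\R^d$, or a field on $\Z^d$ extended to $\R^d$ by $\eta(x)=\eta(\lfloor x\rfloor)$. Let $\mathcal D_\varepsilon$ be the partition of $\R^d$ into the cubes $\varepsilon(n+[0,1)^d)$, $n\in\Z^d$. The average of a function $v$ over a cube $Q$ is denoted by $v[Q]$. We fix a bounded measurable set $\Delta$ with $|\Delta|>0$ and put
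\[
K_r:=\int_{r\Delta}G(\eta(x))\dd x .
\]

\begin{definition}
The field $\eta$ is log-concave if every vector $(\eta(x_1),\dots,\eta(x_n))$ has a log-concave density on the affine hull of its support.
\end{definition}

Log-concavity is preserved by linear maps, sums of independent vectors and weak limits, and it implies that all moments are finite.

\begin{definition}
Let $\xi$ have finite moments. Its Appell polynomials are defined by $A_0=1$, $A_j'=jA_{j-1}$ and $\E A_j(\xi)=0$ for $j\ge1$. We write $\wick{\xi^j}:=A_j(\xi)$.
\end{definition}

The coefficients of $A_j$ are polynomials in the moments of $\xi$, and $\wick{(c\xi)^j}=c^j\wick{\xi^j}$. For a standard normal $\xi$ one gets the Hermite polynomials $H_j$.

\begin{definition}\label{rank}
The Appell coefficients of $G\in\mathcal S_m$ are $C_j:=\E G^{(j)}(\eta(0))$, $j\le m$. The function $G$ has Appell rank $\kappa\ge1$ if $C_\kappa\neq0$ and $C_j=0$ for $1\le j<\kappa$.
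\end{definition}

For Gaussian fields this is the Hermite rank.

Let $0<\alpha<d$, and let $c_2(d,\alpha)\|\lambda\|^{\alpha-d}$ be the spectral density of the kernel $\Gamma_\infty(x,y):=\|x-y\|^{-\alpha}$. Denote by $\Phi_0$ the centred generalized Gaussian field with covariance $\Gamma_\infty$, by $W$ the complex white noise in its spectral representation, and put $K_\Delta(\lambda)=\int_\Delta e^{i(\lambda,u)}\dd u$. For $\kappa\alpha<d$ the \emph{Hermite-type distribution} is the law of the multiple Wiener--It\^o integral
\[
X_\kappa(\Delta):=c_2^{\kappa/2}(d,\alpha)\int_{\R^{d\kappa}}'K_\Delta(\lambda_1+\dots+\lambda_\kappa)\prod_{j=1}^\kappa\frac{W(\mathrm d\lambda_j)}{\|\lambda_j\|^{(d-\alpha)/2}} .
\]
For $\kappa=2$ it is the Rosenblatt-type distribution of \cite{alo}. The uniform metric is $\rho(Y,Z):=\sup_z|P(Y\le z)-P(Z\le z)|$, and $d_{TV}\ge\rho$ is the total variation distance.

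Let $\Gamma$ be a positive definite function. We write $\Gamma(x,y)=\Gamma(x-y)$, or $\Gamma(x,y)=\Gamma(\lfloor x\rfloor-\lfloor y\rfloor)$ in the lattice case. For a signed measure $T$ on $(\R^d)^j$ we put
\[
\|T\|_\Gamma^2:=\iint\prod_{i=1}^j\Gamma(x_i,y_i)\,T(\mathrm dx)\,T(\mathrm dy).
\]
Derivatives of functionals of $\eta$ are regarded as such measures. If $F=g(\eta(x_1),\dots,\eta(x_n))$, then
\[
\nabla^jF:=\sum_{i_1,\dots,i_j}\partial_{i_1}\cdots\partial_{i_j}g(\eta(x_1),\dots,\eta(x_n))\;\delta_{x_{i_1}}\otimes\dots\otimes\delta_{x_{i_j}} .
\]
For a test function $\varphi$ we use in the same way
\begin{equation}\label{grad}
\nabla^j\!\int\varphi\, g(\eta)=\int\varphi(x)g^{(j)}(\eta(x))\,\delta_x^{\otimes j}\dd x,\qquad
\nabla^jg\Big(\int\varphi\eta\Big)=g^{(j)}\Big(\int\varphi\eta\Big)(\varphi\dd x)^{\otimes j}.
\end{equation}

\section{Assumptions and auxiliary results}\label{s3}

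Let $L$ be slowly varying at infinity and $\sigma^2(r):=r^{-\alpha}L(r)$.

\begin{assumption}\label{a1}
The field $\eta$ is log-concave, and $B(x):=\E\eta(0)\eta(x)\sim\sigma^2(\|x\|)$ as $\|x\|\to\infty$.
\end{assumption}

Most of our estimates use only the following property.

\begin{assumption}\label{a2}
All moments of $\eta(0)$ are finite. There is a positive definite function $\Gamma$, continuous in the case of $\R^d$, such that $\Gamma(x)\sim c_\Gamma\sigma^2(\|x\|)$ with $c_\Gamma>0$, and
\begin{equation}\label{P}
\Var F\le\E\|\nabla F\|_\Gamma^2
\end{equation}
for all $F=g(\eta(x_1),\dots,\eta(x_n))$ with $g\in\mathcal S_1$.
\end{assumption}

\begin{theorem}{\rm\cite[Theorem 1.1]{bkl}}\label{kls}
There is a universal constant $C_*$ such that, for every $n$, every centred log-concave vector $Y$ in $\R^n$ with identity covariance, and every locally Lipschitz $g$ with $\E g^2(Y)<\infty$, one has $\Var g(Y)\le C_*\E\|\nabla g(Y)\|^2$.
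\end{theorem}

\begin{lemma}\label{l1}
Assumption~\ref{a1} implies Assumption~\ref{a2} with $\Gamma=C_*B$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the covariance matrix of $(\eta(x_1),\dots,\eta(x_n))$. This vector equals $\Sigma^{1/2}Y$, where $Y$ is log-concave with identity covariance on the range of $\Sigma$. Apply Theorem~\ref{kls} to $g(\Sigma^{1/2}\,\cdot)$.
\end{proof}

\begin{lemma}\label{iter}
Let Assumption~\ref{a2} hold. Let $F$ be a linear combination of functionals $g(\eta(x_1),\dots,\eta(x_n))$ and of the functionals in \eqref{grad}, all with $g\in\mathcal S_m$. Then
\begin{equation}\label{it}
\E F^2\le\sum_{j=0}^{m-1}\|\E\nabla^jF\|_\Gamma^2+\E\|\nabla^mF\|_\Gamma^2 .
\end{equation}
Moreover, $\|\int\varphi\eta\|_q\le C(q)\|\varphi\dd x\|_\Gamma$ for all $q<\infty$.
\end{lemma}

\begin{proof}
Suppose first that $F$ depends on finitely many values $\eta(x_i)$, and write the matrix $(\Gamma(x_i,x_l))$ as $M^{\mathsf T}M$. Then $\|\nabla^jF\|_\Gamma$ is the Euclidean norm of $M^{\otimes j}$ applied to the array of $j$-th derivatives. Applying \eqref{P} to each entry and summing gives
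\[
\E\|\nabla^jF\|_\Gamma^2\le\|\E\nabla^jF\|_\Gamma^2+\E\|\nabla^{j+1}F\|_\Gamma^2,\qquad 0\le j<m,
\]
and \eqref{it} follows. This covers the lattice case. On $\R^d$ we replace $\eta(x)$ by $\eta(\lfloor nx\rfloor/n)$, which converges to $\eta(x)$ in every $L_q$, uniformly in $x$. Since $\Gamma$ is continuous, both sides of \eqref{it} converge. For $\xi=\int\varphi\eta$ the case $m=1$ gives $\E\xi^{2j}\le(\E\xi^j)^2+j^2\|\varphi\dd x\|_\Gamma^2\,\E\xi^{2j-2}$, and the moment bound follows by induction.
\end{proof}

The rescaled field $\eta_r(x):=\eta(rx)/\sigma(r)$ satisfies \eqref{it} with the kernel $\Gamma_r(x,y):=\Gamma(rx,ry)/\sigma^2(r)$. Let $Q_x$ be the cube of $\mathcal D_\varepsilon$ that contains $x$, and let $u_x$ be the uniform distribution on $Q_x$. For $1\le k<d/\alpha$ and a test function $\varphi$ we define
\[
X_{r,k}(\varphi):=\int\varphi(x)\wick{\eta_r(x)^k}\dd x,\qquad
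X^\varepsilon_{r,k}(\varphi):=\int\varphi(x)\wick{\eta_r[Q_x]^k}\dd x,
\]
\[
T(\varphi):=\int\varphi(x)\,\delta_x^{\otimes k}\dd x,\qquad
T_\varepsilon(\varphi):=\int\varphi(x)\,u_x^{\otimes k}\dd x .
\]

\begin{lemma}\label{coarse}
Under Assumption~\ref{a2},
\begin{equation}\label{co}
\|X_{r,k}(\varphi)\|_2\le k!\,\|T(\varphi)\|_{\Gamma_r},\qquad
\|X_{r,k}(\varphi)-X_{r,k}^\varepsilon(\varphi)\|_2\le k!\,\|T(\varphi)-T_\varepsilon(\varphi)\|_{\Gamma_r}.
\end{equation}
As $r\to\infty$, the norms on the right converge to the corresponding norms for the kernel $c_\Gamma\Gamma_\infty$. As $\varepsilon\to0$, $\|T(\varphi)-T_\varepsilon(\varphi)\|_{\Gamma_\infty}\to0$ uniformly over all $|\varphi|\le1$ supported in a fixed bounded set.

If $\Gamma(x)=C(1+\|x\|^2)^{-\alpha/2}$, $L$ is constant and $\beta<\min(1,d-k\alpha)$, then
\begin{equation}\label{coq}
\|T(\varphi)-T_\varepsilon(\varphi)\|^2_{\Gamma_r}+\|T(\varphi)-T_\varepsilon(\varphi)\|^2_{\Gamma_\infty}\le C\varepsilon^\beta,\qquad r^{-1}\le\varepsilon\le1 .
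\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $A_k$ of orders $j<k$ are multiples of $A_{k-j}$, so they have zero mean, and $A_k^{(k)}=k!$. Hence \eqref{co} is a case of \eqref{it} with $m=k$. Next,
\begin{equation}\label{TT}
\|T(\varphi)-T_\varepsilon(\varphi)\|^2_{\Gamma_r}=\iint\varphi(x)\varphi(y)\big(\Gamma_r^k-2(\Gamma_r')^k+(\Gamma_r'')^k\big)(x,y)\dd x\dd y,
\end{equation}
where $\Gamma_r'$ is $\Gamma_r$ averaged over the cubes of $\mathcal D_\varepsilon$ in the second variable, and $\Gamma_r''$ is $\Gamma_r$ averaged in both variables. By Potter's bounds \cite[Theorem 1.5.6]{bin} and the boundedness of $\Gamma$, for any $\delta>0$ and large $r$ we have $|\Gamma_r(x,y)|\le C\|x-y\|^{-\alpha-\delta}$ on bounded sets. Therefore $\Gamma_r\to c_\Gamma\Gamma_\infty$ in $L_k$ on bounded sets. The averaging operators are contractions of $L_k$ and converge strongly to the identity as $\varepsilon\to0$. This proves both limit statements.

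In the special case $\Gamma_r\le C\Gamma_\infty$ and $\Gamma_r',\Gamma_r''\le C\varepsilon^{-\alpha}$, so the pairs with $\|x-y\|\le 8\sqrt d\,\varepsilon$ contribute $O(\varepsilon^{d-k\alpha})$ to \eqref{TT}. For the other pairs the integrand is $O(\varepsilon\|x-y\|^{-k\alpha-1})$. The same holds for $\Gamma_\infty$, which gives \eqref{coq}.
\end{proof}

\begin{definition}
A family $\Phi=(\Phi[Q])$, indexed by the dyadic cubes $Q\in\bigcup_{n\ge0}\mathcal D_{2^{-n}}$, is a scaling limit of $\eta$ if the finite-dimensional distributions of $(\eta_r[Q])$ converge to those of $\Phi$ along some sequence $r\to\infty$.
\end{definition}

\begin{lemma}\label{wickl}
Let Assumption~\ref{a2} hold and $k\alpha<d$. Every sequence $r\to\infty$ has a subsequence along which $\eta$ has a scaling limit $\Phi$. The variables $X^\varepsilon_{\Phi,k}(\varphi):=\int\varphi(x)\wick{\Phi[Q_x]^k}\dd x$ converge in $L_2$, as $\varepsilon=2^{-n}\to0$, to a limit $X_{\Phi,k}(\varphi)$, the $k$-th Wick power of $\Phi$. Along the subsequence, $X_{r,k}(\varphi)\to X_{\Phi,k}(\varphi)$ in distribution, jointly for finitely many pairs $(k,\varphi)$, and the second moments converge. For the Gaussian field $\Phi_0$ and every $\varepsilon>0$,
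\begin{equation}\label{gau}
\E\big(X_k(\Delta)-X^\varepsilon_{\Phi_0,k}(\chi_\Delta)\big)^2=k!\,\|T(\chi_\Delta)-T_\varepsilon(\chi_\Delta)\|^2_{\Gamma_\infty},
\end{equation}
so that $X_{\Phi_0,k}(\chi_\Delta)=X_k(\Delta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{iter} every moment of $\eta_r[Q]$ is bounded for large $r$. A diagonal argument gives the subsequence, and all joint moments converge along it. So do the coefficients of the Appell polynomials. Hence $X^\varepsilon_{r,k}(\varphi)\to X^\varepsilon_{\Phi,k}(\varphi)$ jointly in distribution and with all moments. By Lemma~\ref{coarse},
\[
\lim_{\varepsilon\to0}\limsup_{r\to\infty}\|X_{r,k}(\varphi)-X^\varepsilon_{r,k}(\varphi)\|_2=0.
\]
It follows that $X^\varepsilon_{\Phi,k}(\varphi)$ is a Cauchy sequence and that the two limits can be interchanged. Finally, $\wick{\Phi_0[Q]^k}$ is the multiple Wiener--It\^o integral of the $k$-th tensor power of the kernel of $\Phi_0[Q]$, so \eqref{gau} is the isometry property.
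\end{proof}

Without Gaussianity there is no isometry, and it is not obvious that Wick powers are non-zero. We derive this from convexity. Two facts about the quadratic Wasserstein distance $\mathbb W_2$ are needed. First, if $\mu$ has Poincar\'e constant $C_P$, then $\mathbb W_2(\mu,\mu')\le2\sqrt{C_P}\,\|\mathrm d\mu'/\mathrm d\mu-1\|_{L_2(\mu)}$, see \cite[Theorem 1]{pey}. Second, if $\mu$ is log-concave, then $\mu'\mapsto\int(\mathrm d\mu'/\mathrm d\mu)^2\dd\mu$ is convex along $\mathbb W_2$-geodesics, see \cite[Theorem 9.4.12]{ags}.

\begin{lemma}\label{nondeg}
Under Assumption~\ref{a1}, $\Var X_{\Phi,k}(\chi_\Delta)>0$ for every scaling limit $\Phi$ and every $1\le k<d/\alpha$.
\end{lemma}

\begin{proof}
The field $\Phi$ is log-concave with covariance $\Gamma_\infty$. The quadratic form $\varphi\mapsto\E X_{\Phi,k}(\varphi)^2$ is the limit of $\E X_{r,k}(\varphi)^2$. It is therefore translation invariant; in the lattice case, approximate a shift by shifts from $r^{-1}\Z^d$ and use \eqref{co}. By \eqref{co} it is at most $C\iint\varphi(x)\varphi(y)\|x-y\|^{-k\alpha}\dd x\dd y$. By the Bochner--Schwartz theorem it has a spectral measure, and this measure has a density bounded by $C\|\lambda\|^{k\alpha-d}$. Suppose that $X_{\Phi,k}(\chi_\Delta)=0$. Since $K_\Delta\neq0$ almost everywhere, the density vanishes, and so
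\begin{equation}\label{zero}
X_{\Phi,k}(\varphi)=0\quad\text{for all test functions }\varphi .
\end{equation}

Let $D=[0,1)^d$ and let $\varepsilon$ be dyadic. Let $\mu$ be the law of the vector $(\Phi[Q])$, $Q\in\mathcal D_\varepsilon$, $Q\subset D$. Its covariance matrix $\Sigma$ is non-singular. We identify vectors $v$ with step functions on $D$ and use the norm $|v|_\Sigma=\|\Sigma^{-1/2}v\|$. Let $\mu_\pm$ be $\mu$ conditioned on $\pm\Phi[D]>0$. Let $(Y_-,Y_+)$ be their optimal coupling for the cost $|\cdot|_\Sigma^2$, and put $v=Y_+-Y_-$. The constants below do not depend on $\varepsilon$.

The densities $\mathrm d\mu_\pm/\mathrm d\mu$ are bounded, so Theorem~\ref{kls} and the first fact above give $\E|v|^2_\Sigma\le C$. Also $\E v[D]=2c_0$ with a constant $c_0>0$, and $|v[D]|\le C|v|_\Sigma$. By the Paley--Zygmund and Chebyshev inequalities, there is $M$ such that the event
\[
A=\{v[D]\ge c_0,\ |v|_\Sigma\le M\}
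\]
has probability at least $c$.

By the second fact, for $0\le t\le1$ the law of $Y_-+tv$ has a density with respect to $\mu$ whose $L_2(\mu)$-norm is at most $C$. Hence $\E|P(Y_-+tv)|\le C\|P\|_{L_2(\mu)}$ for every $P$. Take for $P$ the polynomial $X^\varepsilon_{\Phi,k}(\chi_Q)$, where $Q\subset D$ is a fixed dyadic cube. The $k$-th difference of $t\mapsto P(Y_-+tv)$ with step $1/k$ equals $k!\,k^{-k}\int_Qv^k$. By \eqref{zero},
\begin{equation}\label{small}
\E\Big|\int_Qv^k\Big|\le C\|X^\varepsilon_{\Phi,k}(\chi_Q)\|_2\to0,\qquad\varepsilon\to0 .
\end{equation}

By Lemma~\ref{coarse} we can fix a dyadic $\delta$ such that $M^k\|T_\varepsilon(\varphi)-T_\delta(\varphi)\|_{\Gamma_\infty}\le c_0^k/2$ for all $\varepsilon\le\delta$ and all $|\varphi|\le\chi_D$. Let $\varphi$ equal the sign of $v[Q]^k$ on each $Q\in\mathcal D_\delta$, $Q\subset D$. By the Cauchy--Schwarz and Jensen inequalities, on $A$ we have
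\[
\sum_Q\Big|\int_Qv^k\Big|\ge\int\varphi v^k\ge\sum_Q|Q|\,|v[Q]|^k-\|T_\varepsilon(\varphi)-T_\delta(\varphi)\|_{\Gamma_\infty}|v|_\Sigma^k\ge c_0^k/2 .
\]
This contradicts \eqref{small}.
\end{proof}

\begin{lemma}\label{smooth}
Let $Z$ be an $L_2$-limit of polynomials of degree at most $k$ in log-concave vectors, and let $\Var Z\ge c$. Then $Z$ has a continuous distribution function, and for all $Y$ and $Y'$
\[
\rho(Y,Z)\le\rho(Y',Z)+C\|Y-Y'\|_2^{2/(2k+1)},
\]
where $C$ depends only on $k$ and $c$.
\end{lemma}

\begin{proof}
A polynomial $P$ of degree at most $k$ in a log-concave vector satisfies $\|P\|_2^{1/k}\,\mathrm{Prob}(|P|\le t)\le Ckt^{1/k}$, see \cite[Theorem 8]{cw}. Hence $\sup_zP(|Z-z|\le t)\le Ct^{1/k}$, and
\[
\rho(Y,Z)\le\rho(Y',Z)+Ct^{1/k}+t^{-2}\|Y-Y'\|_2^2.
\]
Choose $t=\|Y-Y'\|_2^{2k/(2k+1)}$.
\end{proof}

We now turn to Gibbs fields. Let $V\in C^\infty(\R)$ be even, with $\inf V''>0$ and with $V^{(j)}$ bounded for each $j\ge2$. We put $J(0)=0$ and consider two couplings on $\Z^d$:
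\begin{itemize}
\item the \emph{long-range} coupling $J(z)=\|z\|^{-d-s}$, where $0<s<\min(2,d)$;
\item the \emph{nearest-neighbour} coupling $J(z)=\chi_{\{\|z\|=1\}}$, where $s:=2<d$.
\end{itemize}
In both cases $\alpha:=d-s$. Let $\mu_{n,m}$ be the probability measure on $n$-periodic functions $\phi$ on $\Z^d$ with density proportional to
\[
\exp\Big(-\frac12\sum_{x\in\Z^d\cap[0,n)^d}\Big(m\phi(x)^2+\sum_{z\in\Z^d}J(z)V(\phi(x)-\phi(x+z))\Big)\Big).
\]

\begin{assumption}\label{a3}
The law of $\eta$ is a weak limit of $\mu_{n,m}$ along a sequence with $n\to\infty$, $m\to0$ and $m\ge n^{-s}$.
\end{assumption}

\begin{lemma}\label{ex}
Such limits exist. They are homogeneous, symmetric and log-concave. They satisfy Assumption~\ref{a2} with constant $L$ and $\Gamma(x)=C(1+\|x\|^2)^{-\alpha/2}$, and the spectral density $f$ of $\Gamma$ on $\Pi$ satisfies $f(\lambda)\asymp\|\lambda\|^{-s}$. For every function $F\in\mathcal S_1$ of finitely many values of $\eta$ and every finitely supported $h$,
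\begin{equation}\label{ibp}
\E\sum_xh(x)\partial_xF=\E FS_h,\qquad S_h:=\sum_{x,z}h(x)J(z)V'(\eta(x)-\eta(x+z)),
\end{equation}
where $\partial_x=\partial/\partial\eta(x)$. Given the other values, $\eta(0)$ has a conditional density $q(u\,|\,\eta)$ proportional to $\exp(-\sum_yJ(y)V(u-\eta(y)))$.
\end{lemma}

\begin{proof}
On $\R^d$ the Cauchy covariance $(1+\|x\|^2)^{-\alpha/2}$ has the spectral density $c\|\lambda\|^{-s/2}K_{s/2}(\|\lambda\|)$, with the modified Bessel function $K_{s/2}$, see \cite[Section 5]{alo}. This density is positive, decays exponentially and is of order $\|\lambda\|^{-s}$ at the origin. Its periodization is therefore comparable to $\|\lambda\|^{-s}$ on $\Pi$.

We have $\sum_zJ(z)(1-\cos(\lambda,z))\ge c\|\lambda\|^s$ on $\Pi$. So the Hessian of the Hamiltonian of $\mu_{n,m}$ dominates the convolution operator with symbol $c\|\lambda\|^s+n^{-s}$. By the Brascamp--Lieb inequality \cite[Theorem 4.1]{bl},
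\[
\Var F\le n^{-d}\sum_{\lambda\in(2\pi/n)\Z^d\cap(-\pi,\pi]^d}\frac{\E|\widehat{\nabla F}(\lambda)|^2}{c\|\lambda\|^s+n^{-s}}\qquad\text{under }\mu_{n,m}.
\]
Since $s<d$, these Riemann sums are bounded. As in Lemma~\ref{iter}, every moment of $\phi(0)$ is bounded, which gives tightness. In the limit we get $\Var F\le C\int_\Pi\E|\widehat{\nabla F}(\lambda)|^2\|\lambda\|^{-s}\dd\lambda$, which implies \eqref{P}. Homogeneity, symmetry, log-concavity and integration by parts also pass to the limit, and the last of these gives \eqref{ibp}. Taking $h=\chi_{\{0\}}$ in \eqref{ibp} shows that the conditional law of $\eta(0)$ has the logarithmic derivative $-\sum_yJ(y)V'(u-\eta(y))$, which identifies it.
\end{proof}

The next lemma extends Definition~\ref{rank} to all square-integrable functions. It bounds the remainder of the Appell expansion in the same way as orthogonality bounds the remainder of a Hermite expansion.

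\begin{lemma}\label{arc}
Under Assumption~\ref{a3} the density $p$ of $\eta(0)$ is smooth, and $p^{(j)}/p\in L_2(p)$ for all $j$. For $G\in L_2(p)$ put $C_j:=(-1)^j\int G(u)p^{(j)}(u)\dd u$. Then for every $m\ge0$ and every finitely supported $a$
\begin{equation}\label{arcones}
\E\Big(\sum_xa(x)\Big(G(\eta(x))-\sum_{j=0}^m\frac{C_j}{j!}\wick{\eta(x)^j}\Big)\Big)^2\le C\|G\|^2_{L_2(p)}\sum_{x,y}|a(x)a(y)|\,\Gamma(x-y)^{m+1},
\end{equation}
where $C$ does not depend on $G$ or $a$.
\end{lemma}

\begin{proof}
We first take $G\in C_c^\infty(\R)$ with $\|G\|_{L_2(p)}=1$. Put $\tilde G(\eta)=\int G(u)q(u\,|\,\eta)\dd u$, and let $\tilde G_x$ be its translate by $x$.

For $\mathbf y=(y_1,\dots,y_j)$ let $\partial_{\mathbf y}=\partial_{y_1}\cdots\partial_{y_j}$, and let $J(\mathbf y)$ be the product of $J(y)$ over the distinct points $y$ of $\mathbf y$. The derivative $\partial_{\mathbf y}\tilde G$ is a sum over the partitions of $\{1,\dots,j\}$ such that $y_i$ is constant on each block. Each term is a joint cumulant, under $q$, of $G(u)$ and of one function $\pm J(y)V^{(l)}(u-\eta(y))$ for each block, where $y$ is the point and $l$ the size of the block. The density $q$ is uniformly log-concave, and $V^{(l)}$ is Lipschitz for $l\ge1$. So the centred moments of $V^{(l)}(u-\eta(y))$ under $q$ are bounded uniformly in $\eta$. As $J\le1$, H\"older's inequality yields
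\begin{equation}\label{der}
|\partial_{\mathbf y}\tilde G|\le CJ(\mathbf y)\Big(\int G^2(u)q(u\,|\,\eta)\dd u\Big)^{1/2},\qquad\|\partial_{\mathbf y}\tilde G\|_2\le CJ(\mathbf y).
\end{equation}
Note that $\sum_{\mathbf y}J(\mathbf y)(1+\sum_i\|y_i\|^{s/2})<\infty$.

Adding a constant $t$ to all values of $\eta$ translates $q$ by $t$. Hence $\E G(\eta(0)+t)=\E\tilde G(\eta+t)$, and differentiation gives
\begin{equation}\label{sumrule}
\E G^{(j)}(\eta(0))=\sum_{\mathbf y}\E\partial_{\mathbf y}\tilde G .
\end{equation}
By \eqref{der} this is a bounded linear functional of $G\in L_2(p)$. The statements about $p$ follow, and \eqref{sumrule} equals $C_j$. By density it suffices to prove \eqref{arcones} for $G\in C_c^\infty(\R)$.

Let $N_x=G(\eta(x))-\tilde G_x$. It has zero conditional mean given $\eta(y)$, $y\ne x$. For $y\ne x$ we therefore have $\E N_xN_y=-\E N_x\tilde G_y$. The Poincar\'e inequality for the conditional law of $\eta(x)$ and \eqref{der} give
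\[
|\E N_xN_y|\le C\|\partial_x\tilde G_y\|_2\le CJ(x-y).
\]
Thus $\E(\sum a(x)N_x)^2\le C|a|_2^2$.

It remains to bound $F=\sum_xa(x)\big(\tilde G_x-\sum_{j\le m}C_j\wick{\eta(x)^j}/j!\big)$. Inequality \eqref{it} applies to $F$: replace $\eta$ by zero outside a large ball, and pass to the limit using \eqref{der}. We have $\E F=0$, and by \eqref{sumrule}, for $1\le j\le m$,
\[
\E\nabla^jF=\sum_{\mathbf y}\big(\E\partial_{\mathbf y}\tilde G\big)\,U_{\mathbf y},\qquad
U_{\mathbf y}:=\sum_xa(x)\big(\delta_{x+y_1}\otimes\dots\otimes\delta_{x+y_j}-\delta_x^{\otimes j}\big).
\]
Since $s\le2$, we have $|e^{i(\lambda,y)}-1|^2f(\lambda)\le C\|y\|^s$. As $f$ is integrable,
\[
\|U_{\mathbf y}\|_\Gamma^2=\int_{\Pi^j}|\hat a(\lambda_1+\dots+\lambda_j)|^2\,\big|e^{i\sum_l(\lambda_l,y_l)}-1\big|^2\prod_lf(\lambda_l)\dd\lambda_l\le C|a|_2^2\sum_l\|y_l\|^s .
\]
Summing over $\mathbf y$ gives $\|\E\nabla^jF\|_\Gamma\le C|a|_2$. The polynomial part of $F$ does not contribute to $\nabla^{m+1}F$. By Minkowski's inequality in $\mathbf y$ and \eqref{der},
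\[
\big(\E\|\nabla^{m+1}F\|_\Gamma^2\big)^{1/2}\le C\sum_{\mathbf y}J(\mathbf y)\Big(\sum_{x,x'}|a(x)a(x')|\,\Gamma(x-x')^{m+1}\Big)^{1/2}.
\]
The inner sum is at least $c|a|_2^2$, and \eqref{arcones} follows.
\end{proof}

The last lemma is a quantitative central limit theorem for the long-range coupling. Let $\eta'(0)$ be an independent copy of $\eta(0)$, and put
\[
\bar\theta:=\E V''(\eta(0)-\eta'(0)),\qquad
\omega:=\int_{\R^d}\frac{1-\cos z_1}{\|z\|^{d+s}}\dd z,\qquad
L_0:=\frac1{(2\pi)^dc_2(d,\alpha)\,\omega\,\bar\theta}.
\]

\begin{lemma}\label{clt}
Let Assumption~\ref{a3} hold with the long-range coupling and $\alpha<d/2$. Let $0<\gamma<\min(\alpha,2-s)$ and $\Phi_1:=\sqrt{L_0}\,\Phi_0$. For all integers $\ell,n\ge1$ and all distinct cubes $Q_1,\dots,Q_n\in\mathcal D_\ell$,
\begin{equation}\label{tv}
d_{TV}\big((\eta[Q_i])_{i\le n},(\Phi_1[Q_i])_{i\le n}\big)\le C(n\ell^{-\gamma})^{1/2}.
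\end{equation}
If $\tau^2=\Var\Phi_1[Q_1]$, then each moment of $\eta[Q_1]/\tau$ differs from the corresponding standard normal moment by $O(\ell^{-\gamma/2})$.
\end{lemma}

\begin{proof}
We show that $S_h$ in \eqref{ibp} is close to a linear functional of $\eta$, so that \eqref{ibp} becomes an approximate Gaussian integration by parts formula.

\emph{Step 1: linearization.} Put $\theta(z)=\E V''(\eta(0)-\eta(z))$ and $h_z(x)=h(x)-h(x+z)$. Let $\mathcal L$ be the convolution operator with symbol $\psi(\lambda)=\sum_zJ(z)\theta(z)(1-\cos(\lambda,z))$. Since $V'$ is odd,
\[
S_h=(\eta,\mathcal Lh)+\frac12\sum_zJ(z)F_z,\qquad
F_z:=\sum_xh_z(x)\big(V'(\eta_z(x))-\theta(z)\eta_z(x)\big),
\]
where, in this step only, $\eta_z(x)=\eta(x)-\eta(x+z)$. We have $\E F_z=0$, and $\E\nabla F_z=0$ by the choice of $\theta(z)$. Put $\Theta_z(x)=2\Gamma(x)-\Gamma(x+z)-\Gamma(x-z)$. As $V'''$ is bounded, \eqref{it} with $m=2$ and Parseval's identity give
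\[
\E F_z^2\le C|h_z|_2^2\sum_x\Theta_z(x)^2\le C|h_z|_2^2\int_\Pi\min(1,\|\lambda\|\|z\|)^4\|\lambda\|^{-2s}\dd\lambda\le C|h_z|_2^2\,\|z\|^{s-\alpha}.
\]
The last step uses $d<2s<d+4$. Define
\[
\mathcal N(h)^2:=\int_\Pi|\hat h(\lambda)|^2\|\lambda\|^{s+\gamma}\dd\lambda .
\]
Since $s+\gamma<2$, we have $|h_z|_2\le C\|z\|^{(s+\gamma)/2}\mathcal N(h)$. Therefore
\begin{equation}\label{st1}
\|S_h-(\eta,\mathcal Lh)\|_2\le C\mathcal N(h)\sum_{z\ne0}\|z\|^{-d-(\alpha-\gamma)/2}\le C\mathcal N(h).
\end{equation}

\emph{Step 2: the symbol.} Fix $\lambda\in\Pi$ and put $w(z)=J(z)(1-\cos(\lambda,z))$. Then $0\le w(z)\le C\|\lambda\|^{s+\gamma/2}\|z\|^{\gamma/2-d}$. The restriction of $\|z\|^{\gamma/2-d}$ to $2^j\le\|z\|<2^{j+1}$ has $\Gamma$-norm $O(2^{j(\gamma-\alpha)/2})$. Hence $\|w\|_\Gamma\le C\|\lambda\|^{s+\gamma/2}$. Consider the random function
\[
\Psi(u)=\sum_zw(z)\big(V''(u-\eta(z))-\E V''(u-\eta(z))\big),\qquad u\in\R .
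\]
By \eqref{P}, $\E\Psi(u)^2+\E\Psi'(u)^2\le C\|w\|_\Gamma^2$ for every $u$. Also $\sup_{[j,j+1]}\Psi^2\le2\int_j^{j+1}(\Psi^2+\Psi'^2)$. Consequently,
\[
\Big|\psi(\lambda)-\bar\theta\sum_zw(z)\Big|=|\E\Psi(\eta(0))|\le C\|w\|_\Gamma\sum_{j\in\Z}P(j\le\eta(0)<j+1)^{1/2}\le C\|\lambda\|^{s+\gamma/2}.
\]
Let $t=\max(0,s+\gamma/2-1)$, so that $t<\min(1,s)$. As a function on $\R^d\setminus\{0\}$, $w$ has gradient $O(\|\lambda\|^{1+t}\|z\|^{t-d-s})$, and its integral over $[-1/2,1/2]^d$ is $O(\|\lambda\|^2)$. So $\sum_zw(z)$ differs from $\int w=\omega\|\lambda\|^s$ by $O(\|\lambda\|^{s+\gamma/2})$. We obtain
\begin{equation}\label{st2}
\psi(\lambda)=\bar\theta\omega\|\lambda\|^s+O(\|\lambda\|^{s+\gamma/2}).
\end{equation}

Let $D=[0,1)^d$. The Gaussian lattice field $\zeta(x)=\Phi_1[x+D]$ has the spectral density
\[
\frac1{(2\pi)^d\psi_0(\lambda)}:=\frac1{(2\pi)^d\bar\theta\omega}\sum_{k\in\Z^d}\frac{|K_D(\lambda+2\pi k)|^2}{\|\lambda+2\pi k\|^s}.
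\]
Since $\sum_k|K_D(\lambda+2\pi k)|^2=1$ and $|K_D(\lambda)|^2=1+O(\|\lambda\|^2)$, we get $\psi_0\asymp\|\lambda\|^s$ and $\psi_0=\bar\theta\omega\|\lambda\|^s+O(\|\lambda\|^{2s})$. Let $\mathcal L_0$ be the operator with symbol $\psi_0$, and put $e(h)=S_h-(\eta,\mathcal L_0h)$. By \eqref{P} the field $\eta$ has a spectral density not exceeding $f$, so linear functionals of $\eta$ can be understood as spectral integrals. As $\gamma<s$, \eqref{st1} and \eqref{st2} give
\begin{equation}\label{err}
\|e(h)\|_2\le C\mathcal N(h).
\end{equation}

\emph{Step 3: Fisher information.} Choose a basis $\varphi_1,\dots,\varphi_n$ of the span of the indicators of $Q_i\cap\Z^d$ such that the variables $(\zeta,\varphi_i)$ are independent and standard normal. Put $Y_i=(\eta,\varphi_i)$ and $\hat h_i=\hat\varphi_i/\psi_0$, so that $(h_i,\varphi_j)=\delta_{ij}$. Finitely supported functions are dense for the norm $(\int_\Pi|\hat h|^2\|\lambda\|^s\dd\lambda)^{1/2}$. The quantities $(h,\varphi_j)$, $(\eta,\mathcal L_0h)$ and $e(h)$ are continuous in this norm. So \eqref{ibp} and \eqref{err} extend to $h_i$, and
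\begin{equation}\label{stein}
\E\,\partial_ig(Y)=\E\,g(Y)\big(Y_i+e(h_i)\big),\qquad g\in\mathcal S_1 .
\end{equation}

Each $\varphi_i$ is constant on the cubes of $\mathcal D_\ell$. Thus $\hat\varphi_i$ is the product of a $(2\pi/\ell)$-periodic function and the Dirichlet kernel of one cube, whose modulus is at least $(2\ell/\pi)^d$ on $\Pi/\ell$. By Parseval's identity,
\[
\int_\Pi|\hat\varphi_i|^2\le C\int_{\Pi/\ell}|\hat\varphi_i|^2\le C\ell^{-s}\int_\Pi|\hat\varphi_i|^2\|\lambda\|^{-s}\le C\ell^{-s}.
\]
Together with $\|\lambda\|^{\gamma-s}\le\ell^{-\gamma}\|\lambda\|^{-s}+\ell^{s-\gamma}$ this gives
\[
\|e(h_i)\|_2^2\le C\int_\Pi|\hat\varphi_i|^2\|\lambda\|^{\gamma-s}\dd\lambda\le C\ell^{-\gamma}.
\]
By \eqref{stein}, the Fisher information of $Y$ relative to the standard normal law is at most $\sum_i\|e(h_i)\|_2^2\le Cn\ell^{-\gamma}$. The Gaussian logarithmic Sobolev inequality and Pinsker's inequality now give \eqref{tv}, because $\zeta$ and $\Phi_1$ have the same averages over the cubes $Q_i$.

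For $n=1$ we may take $Y_1=\eta[Q_1]/\tau$. Its moments are bounded uniformly in $\ell$ by Lemma~\ref{iter}. So \eqref{stein} gives $\E Y_1^{j+1}=j\,\E Y_1^{j-1}+O(\ell^{-\gamma/2})$, and the last statement follows by induction.
\end{proof}

\section{Main results}\label{s4}

For a function $G$ of Appell rank $\kappa$ we put
\[
Z_r:=\frac{\kappa!\,(K_r-\E K_r)}{C_\kappa\,r^{d-\kappa\alpha/2}L^{\kappa/2}(r)} .
\]

\begin{theorem}\label{main}
Let Assumption~\ref{a1} hold, let $G\in\mathcal S_{\kappa+1}$ have Appell rank $\kappa$, and let $\kappa\alpha<d$. Then, as $r\to\infty$, the following statements hold.
\begin{itemize}
\item[\rm(i)] $\Var K_r\asymp r^{2d-\kappa\alpha}L^\kappa(r)$.
\item[\rm(ii)] For any $\nu<\min(\alpha,d-\kappa\alpha)$,
\[
\E\big(Z_r-X_{r,\kappa}(\chi_\Delta)\big)^2=O(r^{-\nu}),\qquad
\rho\big(Z_r,X_{r,\kappa}(\chi_\Delta)\big)=O\big(r^{-\nu/(2\kappa+1)}\big).
\]
\item[\rm(iii)] Every sequence $r\to\infty$ has a subsequence along which $\eta$ has a scaling limit $\Phi$. Along any such subsequence, $\rho(Z_r,X_{\Phi,\kappa}(\chi_\Delta))\to0$, and the limit distribution is continuous.
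\item[\rm(iv)] If $\int\varphi\eta_r$ is asymptotically normal for every test function $\varphi$, then $\rho(Z_r,X_\kappa(\Delta))\to0$.
\end{itemize}
\end{theorem}

\begin{rem}\label{r1}
The function $G$ enters the limit only through $\kappa$ and $C_\kappa$, and the field enters only through $\Phi$. The proof shows that the convergence in (iii) and (iv) is joint for several functions and windows. It also shows that the mean-square bound in (ii) and the weak convergence in (iii) need only Assumption~\ref{a2}.
\end{rem}

\begin{proof}
By Lemma~\ref{l1}, Assumption~\ref{a2} holds. Let $A_\kappa$ be the Appell polynomial of $\eta(0)$, and put $R=G-C_0-C_\kappa A_\kappa/\kappa!$. Then $\E R^{(j)}(\eta(0))=0$ for $0\le j\le\kappa$, and $R^{(\kappa+1)}=G^{(\kappa+1)}$. By \eqref{it} with $m=\kappa+1$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{red}
\E\Big(\int_{r\Delta}R(\eta(x))\dd x\Big)^2\le\E\big(G^{(\kappa+1)}(\eta(0))\big)^2\int_{r\Delta}\int_{r\Delta}|\Gamma(x,y)|^{\kappa+1}\dd x\dd y .
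\end{equation}
For every $\delta>0$ the double integral is $O(r^{2d-\min(d,(\kappa+1)\alpha)+\delta})$. Since
\[
Z_r-X_{r,\kappa}(\chi_\Delta)=\frac{\kappa!}{C_\kappa r^d\sigma^\kappa(r)}\int_{r\Delta}R(\eta(x))\dd x,
\]
we obtain the first bound in (ii).

By this bound and Lemma~\ref{wickl}, every sequence has a subsequence with a scaling limit $\Phi$, and along any such subsequence $Z_r\to X_{\Phi,\kappa}(\chi_\Delta)$ in distribution, with convergence of the variances. The limiting variance is finite, and it is positive by Lemma~\ref{nondeg}. Hence the variances of $Z_r$ and $X_{r,\kappa}(\chi_\Delta)$ are bounded away from zero and infinity for large $r$. This proves (i).

Both $X_{r,\kappa}(\chi_\Delta)$ and $X_{\Phi,\kappa}(\chi_\Delta)$ are $L_2$-limits of polynomials of degree $\kappa$ in log-concave vectors. Lemma~\ref{smooth} with $Y'=Z=X_{r,\kappa}(\chi_\Delta)$ gives the second bound in (ii). The same lemma shows that the limit distribution is continuous, so the weak convergence holds in the metric $\rho$. This proves (iii).

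Under the condition of (iv), every scaling limit is Gaussian with covariance $\Gamma_\infty$, so it has the law of $\Phi_0$. Statement (iv) follows from (iii) and Lemma~\ref{wickl}.
\end{proof}

\begin{theorem}\label{gibbs}
Let Assumption~\ref{a3} hold. Let $G$ be any function with $\E G^2(\eta(0))<\infty$ and Appell rank $\kappa$ in the sense of Lemma~\ref{arc}, and let $\kappa\alpha<d$.
\begin{itemize}
\item[\rm(i)] With $L$ constant, the mean-square bound of Theorem~\ref{main}(ii) holds, and $Z_r\to X_{\Phi,\kappa}(\chi_\Delta)$ in distribution along every sequence with a scaling limit $\Phi$.
\item[\rm(ii)] Let the coupling be long-range, $\alpha<d/2$ and $L\equiv L_0$. Put $\beta_0:=\min(1,d-\kappa\alpha)$ and $\gamma_0:=\min(\alpha,2-s)$. Then, as $r\to\infty$,
\[
\rho\big(Z_r,X_\kappa(\Delta)\big)=o(r^{-\varkappa})\qquad\text{for any}\qquad\varkappa<\frac1{2\kappa+1}\cdot\frac{\beta_0\gamma_0}{d+\beta_0+\gamma_0}.
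\]
\end{itemize}
\end{theorem}

\begin{rem}
The condition $\alpha<d/2$ is automatic for $\kappa\ge2$, so (ii) covers the whole non-central range $\kappa\alpha<d$. The exponent $\beta_0$ comes from replacing the field by its block averages, and $\gamma_0$ from the normal approximation of these averages. Neither depends on $V$. If $\kappa=2$ and $\Delta$ is a convex window as in \cite{alo}, then $X_2(\Delta)$ has a bounded density \cite[Lemma 3]{alo}, and the same proof gives the factor $1/3$ in place of $1/5$.
\end{rem}

\begin{proof}
Apply \eqref{arcones} with $m=\kappa$ and $a(x)=|r\Delta\cap(x+[0,1)^d)|$. This gives \eqref{red} with the constant $C\|G\|^2_{L_2(p)}$, and hence the mean-square bound. The rest of (i) follows from Lemmas~\ref{ex} and~\ref{wickl}.

To prove (ii), fix $0<\beta<\beta_0$ and $0<\gamma<\gamma_0$, and put
\[
\ell=\big\lceil r^{1-\gamma/(d+\beta+\gamma)}\big\rceil,\qquad\varepsilon=\ell/r,\qquad\delta_r^2=r^{-\beta\gamma/(d+\beta+\gamma)}.
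\]
Then $\varepsilon^\beta\asymp\varepsilon^{-d}\ell^{-\gamma}\asymp\delta_r^2$. Since $\beta\gamma/(d+\beta+\gamma)<\min(\alpha,d-\kappa\alpha)$, part (i), \eqref{co} and \eqref{coq} give
\begin{equation}\label{e1}
\|Z_r-X^\varepsilon_{r,\kappa}(\chi_\Delta)\|_2\le C\delta_r .
\end{equation}

Let $Q_1,\dots,Q_n$ be the cubes of $\mathcal D_\ell$ that meet $r\Delta$, so that $n\le C\varepsilon^{-d}$. With $\tau$ as in Lemma~\ref{clt}, define
\[
P(y_1,\dots,y_n):=\Big(\frac\tau{\sigma(r)}\Big)^\kappa\sum_{i=1}^n\frac{|Q_i\cap r\Delta|}{r^d}\,H_\kappa(y_i/\tau).
\]
The variable $X^\varepsilon_{r,\kappa}(\chi_\Delta)$ is given by the same expression evaluated at $(\eta[Q_i])$, with $H_\kappa$ replaced by the Appell polynomial of $\eta[Q_1]/\tau$. By Lemma~\ref{clt} the coefficients of the two polynomials differ by $O(\ell^{-\gamma/2})$. As $\tau/\sigma(r)\asymp\varepsilon^{-\alpha/2}$ and $\kappa\alpha<d$,
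\begin{equation}\label{e2}
\big\|X^\varepsilon_{r,\kappa}(\chi_\Delta)-P\big((\eta[Q_i])\big)\big\|_2\le C\varepsilon^{-\kappa\alpha/2}\ell^{-\gamma/2}\le C\delta_r .
\end{equation}
By self-similarity, $P((\Phi_1[Q_i]))$ has the law of $X^\varepsilon_{\Phi_0,\kappa}(\chi_\Delta)$. Hence \eqref{tv}, \eqref{gau} and \eqref{coq} yield
\begin{equation}\label{e3}
\rho\big(P((\eta[Q_i])),X^\varepsilon_{\Phi_0,\kappa}(\chi_\Delta)\big)\le C\delta_r,\qquad
\|X^\varepsilon_{\Phi_0,\kappa}(\chi_\Delta)-X_\kappa(\Delta)\|_2\le C\delta_r .
\end{equation}
Applying Lemma~\ref{smooth} twice with $Z=X_\kappa(\Delta)$ and using \eqref{e1}--\eqref{e3}, we obtain
\[
\rho(Z_r,X_\kappa(\Delta))\le C\delta_r^{2/(2\kappa+1)}.
\]
It remains to take $\beta$ and $\gamma$ close enough to $\beta_0$ and $\gamma_0$.
\end{proof}

\section{Examples}\label{s5}

The first example shows that the condition in Theorem~\ref{main}(iv) does not follow from Assumption~\ref{a1}. The other two apply Theorem~\ref{gibbs}.

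\begin{example}\label{ex1}
Let $d=1$ and $0<\alpha<1$. Let $\xi$ be the stationary Brownian motion conditioned to stay in $[-1,1]$ for all time. It is a limit of Gaussian processes conditioned on convex sets, so it is log-concave. It is a reversible diffusion with a spectral gap, and the identity function has finite Dirichlet energy. Hence its spectral density is at most $C/(1+\lambda^2)$. Take independent copies $\xi_j$ and put
\[
\eta'(x)=\epsilon\sum_{j\ge0}2^{-j\alpha/2}\xi_j(2^{-j}x).
\]
The spectral density of $\eta'$ is at most $C\epsilon^2\min(|\lambda|^{\alpha-1},\lambda^{-2})$. The covariance $B(x)=\int_0^1e^{-t|x|}t^{\alpha-1}\dd t\sim c|x|^{-\alpha}$ has a spectral density comparable to $\min(|\lambda|^{\alpha-1},\lambda^{-2})$. So for small $\epsilon$ we can add to $\eta'$ an independent stationary Gaussian process such that the sum $\eta$ has covariance $B$. Then $\eta$ satisfies Assumption~\ref{a1}.

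For $r=2^n$, the average of $\eta_r$ over $[0,1)$ contains the independent summand $c\,\epsilon\int_0^1\xi_n(x)\dd x$. This variable is bounded and non-degenerate, and its law does not depend on $n$. By Cram\'er's decomposition theorem, no scaling limit along $r=2^n$ is Gaussian. Statements (i)--(iii) of Theorem~\ref{main} still apply.
\end{example}

\begin{example}
Take $d=1$, the long-range coupling, and $\Delta=[0,1)$. For integer $r$ we have $K_r=\sum_{x=0}^{r-1}G(\eta(x))$. If $\kappa\ge2$ and $1-1/\kappa<s<1$, then by Theorem~\ref{gibbs} the normalized sums of every square-integrable function of rank $\kappa$ converge to the classical Hermite distribution of order $\kappa$ with Hurst index $1-\kappa(1-s)/2$. Thus every Hermite distribution of order at least two arises from every admissible potential, for instance from $V(u)=u^2/2+b\log\cosh u$ with any $b>0$. All orders also occur for $d=2$, when $2-2/\kappa<s<2$.
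\end{example}

\begin{example}
Let $G(u)=\chi_{\{|u|>u_0\}}$ with $u_0>0$, so that $K_r$ is the volume of a two-sided excursion set. Under Assumption~\ref{a3} the density $p$ is even. It is also strongly log-concave, by \cite[Theorem 4.3]{bl} and the bound on the Hessian in the proof of Lemma~\ref{ex}. Hence $C_1=0$ and $C_2=-2p'(u_0)>0$, and the rank is two at every level. For the long-range coupling with $s>d/2$, the excursion volume therefore has a Rosenblatt-type limit, with the rate given in Theorem~\ref{gibbs}.

For the nearest-neighbour coupling in $d=3$ we have $\alpha=1$. Consider the Gibbs measure of \cite{deu}, which satisfies Assumption~\ref{a3} by a diagonal argument. Its scaling limit is a Gaussian free field \cite{nad,deu}, and this field is isotropic by the lattice symmetry. By Theorem~\ref{gibbs}(i), $r^{-2}(K_r-\E K_r)$ converges in distribution to a non-zero multiple of $X_2(\Delta)$. The same holds for every square-integrable $G$ of rank two, which extends the result of \cite{deu} for $G(u)=u^2$.
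\end{example}

\section{Concluding Remarks}\label{s6}

The reduction principle and the form of the non-central limits have turned out to be consequences of a Poincar\'e inequality whose kernel decays like the covariance. By the KLS theorem, every log-concave field with regularly varying covariance has such an inequality. The scaling limit of the field itself is the only thing left to determine in a particular model, and we have determined it, with a rate, for long-range Gibbs fields.

Two questions remain open. First, for general log-concave fields we have assumed that $G$ is smooth. Indicators and other non-smooth functions were treated only for Gibbs fields, where the one-site conditional distributions provide the missing regularity. We do not know whether Theorem~\ref{main} holds for all bounded measurable $G$. Second, the mean-square bound \eqref{arcones} has the same form as in the Gaussian case, but we do not expect the exponents for the uniform metric in Theorems~\ref{main} and~\ref{gibbs} to be optimal.

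\end{document}
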